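# The Failure of Fubini's Theorem in the Category of Dcpos

Claude

*Autonomous unpublished manuscript*

## Chapter 1. Introduction

**1** Does it matter in which order two independent random choices are made? In domain theory a data type is a directed complete partial order (dcpo), and a random element of it is a continuous valuation. These valuations form the monad $\mathcal V$ of Jones and Plotkin [11, 12]. The order of sampling is irrelevant precisely when $\mathcal V$ is *commutative*, that is, when

$$\int_D \nu(W_x)\,d\mu(x)\ =\ \int_E \mu(W^y)\,d\nu(y) \tag{F}$$

for all valuations $\mu$ and $\nu$ on dcpos $D$ and $E$, and all Scott open $W\subseteq D\times E$. Here $W_x$ and $W^y$ are the sections of $W$. Whether (F) always holds is a problem that goes back to the introduction of $\mathcal V$ in 1989, see [4, 8, 9]. The usual proof of Fubini's theorem does not apply, because a Scott open set need not be a union of open rectangles.

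**II** The answer is negative. I'll prove the following, in ZFC.

1. There are probability valuations on complete lattices for which the right side of (F) is $1$ and the left side is as small as one likes (8 II).
2. The $n!$ iterated integrals of a bounded nonnegative Scott continuous function of $n$ variables vanish together, and obey no other constraint. This is so even for a single valuation, and even on sober dcpos (10 II).
3. Equation (F) does hold when $W$ is a countable union of *arbitrary* rectangles (12 II). As a result the central valuations lie strictly between the point-continuous ones and all valuations (13 IV).

**III** The method has a parallel in Westerbaan's thesis [15], which develops von Neumann algebras from Kadison's axioms, that is, from directed suprema and the functionals that preserve them. Paragraph 51 there shows how such functionals arise. On the bounded measurable functions the integral is not Scott continuous, since the negligible sets form a directed family that covers the whole space. On the quotient $L^\infty$ it is Scott continuous.

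Both halves of this observation have counterparts below. The directed family of negligible sets is built into the space that carries our first valuation. The second valuation comes from a set-valued map that is not Scott continuous, but becomes so when its values are read as projections of $L^\infty$. The third result uses a variant of the ceilings of [15], together with product functionals.

**IV Earlier work** Jones proved (F) for continuous dcpos [11]. It holds more generally when the Scott topology of $D\times E$ is the product topology, and Vickers proved a version for locales [14]. The general problem has been circumvented by shrinking the monad. The minimal valuations and Heckmann's point-continuous valuations [6] give commutative submonads of $\mathcal V$ [4, 8], and so do the central valuations [9].

The closest result known to me is that of Goubault-Larrecq and Jia [3]. They used Lebesgue measure on the Sorgenfrey line to obtain a valuation on a dcpo that is not point-continuous, which leaves (F) undecided. I know of no later solution, but have not been able to check the most recent preprints on this subject.

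**V Debts** The counterexample has the shape of Sierpiński's set [13], which is small on vertical lines and large on horizontal ones, but his construction assumes the continuum hypothesis. A small random set that contains every given point also occurs in the non-commuting Keisler measures of [1]. Open sets minus negligible sets form a topology studied by Hashimoto [5]. Imposing a topology on maximal points by placing directed sets below them goes back to Johnstone [10] and to Zhao and Xi [16].

## Chapter 2. Valuations

**2 Definition** A **dcpo** is a poset in which every directed subset has a supremum. A subset is **Scott open** when it is an upper set that meets every directed set whose supremum it contains. A dcpo always carries this topology, and a product of dcpos carries the Scott topology of the product order. A map between dcpos is continuous iff it preserves directed suprema, and for a map of several variables this may be checked in each variable separately.

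We write $\mathcal O(X)$ for the complete lattice of open subsets of a space $X$. Since $\mathcal O(X)$ is a dcpo, we can also form $\mathcal{OO}(X)$, the lattice of its Scott open subsets.

**II Definition** A **valuation** on a space $X$ is a monotone map $\mu\colon\mathcal O(X)\to[0,1]$ that preserves directed suprema and satisfies

$$\mu(\varnothing)=0,\qquad \mu(U)+\mu(V)=\mu(U\cup V)+\mu(U\cap V).$$

It is a **probability valuation** when $\mu(X)=1$. For bounded lower semicontinuous $f\colon X\to[0,\infty)$ we put

$$\int f\,d\mu\ :=\ \int_0^\infty\mu\{x\colon f(x)>r\}\,dr.$$

**III** We'll use the following standard facts [6, 11].

1. The integral is additive and positively homogeneous in $f$, and preserves bounded directed suprema.
2. For continuous $p\colon X\to Y$ the formula $(p_*\mu)(V):=\mu(p^{-1}(V))$ defines a valuation, and $\int f\,d(p_*\mu)=\int f\circ p\,d\mu$.
3. Let $(\kappa_x)_{x\in X}$ be valuations on $Y$ with $x\mapsto\kappa_x(V)$ lower semicontinuous for each open $V$. Then $V\mapsto\int\kappa_x(V)\,d\mu(x)$ is a valuation, and the integral of $f$ against it is $\int\bigl(\int f\,d\kappa_x\bigr)d\mu(x)$.

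In particular, integrating out one variable of a Scott continuous function leaves a Scott continuous function of the others. Each side of (F) is therefore defined, and is a valuation as function of $W$.

**3** To move valuations from a space $X$ to a complete lattice we use the map

$$e\colon X\to\mathcal{OO}(X),\qquad e(x):=\{U\in\mathcal O(X)\colon x\in U\}.$$

**II Lemma** The map $e$ is sequentially continuous.

**III Proof** Let $x_j\to x$, and let $\mathfrak S\subseteq\mathcal{OO}(X)$ be Scott open with $e(x)\in\mathfrak S$. The set $K_k:=\{x\}\cup\{x_j\colon j\ge k\}$ is compact, so $\mathcal K_k:=\{U\in\mathcal O(X)\colon K_k\subseteq U\}$ is Scott open. The $\mathcal K_k$ increase and have union $e(x)$, so $\mathcal K_k\in\mathfrak S$ for some $k$. For $j\ge k$ we have $\mathcal K_k\subseteq e(x_j)$, and thus $e(x_j)\in\mathfrak S$. ∎

## Chapter 3. The Counterexample

**4** We'll construct a space $X$, a random point of $X$, and a random open subset of $X$, and then ask whether the point lies in the set. The open set will have full measure, and yet each given point will belong to it with only a small probability.

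**II Setting** Let $\mathbb T:=\mathbb R/\mathbb Z$, with its complete Lebesgue probability measure $\lambda$, and let $\mathcal N$ be the collection of negligible subsets of $\mathbb T$. Since $\mathbb T$ is second countable, $\lambda$ preserves directed unions of open sets.

Fix an open set $G\subseteq\mathbb T$ that contains $\mathbb Q/\mathbb Z$ and has measure $\varepsilon:=\lambda(G)<1$. Note that $\varepsilon$ may be taken arbitrarily small.

**III Definition** A non-empty closed set $P\subseteq\mathbb T$ is **thick** when each non-empty relatively open subset of $P$ has positive measure.

Every set of positive measure contains a thick set: take a compact subset of positive measure, and remove the rational open arcs that meet it in a negligible set.

**IV Lemma** For each thick $P$ there is $N_P\in\mathcal N$ such that $P\cap(t-G)$ is dense in $P$ for all $t\notin N_P$.

**V Proof** Let $J$ be a rational open arc that meets $P$. The set $(J\cap P)+\mathbb Q/\mathbb Z$ has positive measure and is invariant under rational rotations, so its complement is negligible. Let $N_P$ be the union of these countably many complements. For $t\notin N_P$ and each such $J$ there is a rational $q$ with $t-q\in J\cap P$, and $t-q\in t-G$. ∎

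### 3.1 The First Valuation

**5 Definition** Let $X$ be the disjoint union

$$X\ :=\ \mathbb T\ \sqcup\ \{(t,M)\colon M\in\mathcal N,\ t\in\mathbb T\setminus M\},$$

and define $\pi\colon X\to\mathbb T$ by $\pi(t)=\pi(t,M)=t$. Whenever we write a pair $(t,M)$ it is understood that $M\in\mathcal N$ and $t\notin M$. Call $U\subseteq X$ **open** when the following hold.

- (O1) If $(t,M)\in U$, then $t\in U$, and $(t,M')\in U$ for every pair with $M\subseteq M'$.
- (O2) If $t\in U$, then $(t,M)\in U$ for some $M$.
- (O3) If $(t,M)\in U$, then $J\setminus M\subseteq U$ for some open arc $J\ni t$.

These conditions are preserved by unions. They are also preserved by finite intersections, where for (O2) one takes the union of the sets $M$ involved and uses (O1). So they define a topology, and $\pi$ is continuous for it.

**II Lemma** The formula $\mu_0(U):=\lambda(U\cap\mathbb T)$ defines a probability valuation on $X$.

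**III Proof** Given an open $U\subseteq X$, let $\tilde U$ be the union of the open arcs $J$ for which $J\setminus U$ is negligible. Countably many of these cover $\tilde U$, so $\tilde U\setminus U$ is negligible. By (O2) and (O3) we have $U\cap\mathbb T\subseteq\tilde U$. Hence $U\cap\mathbb T$ is measurable, and $\mu_0(U)=\lambda(\tilde U)$.

Only the preservation of directed suprema needs more comment. If $U$ is the union of a directed family $(U_i)_i$, then $U\cap\mathbb T$ lies in the directed union $\bigcup_i\tilde U_i$. Thus $\mu_0(U)\le\sup_i\lambda(\tilde U_i)=\sup_i\mu_0(U_i)$. ∎

**IV Lemma** The map $e\colon X\to\mathcal{OO}(X)$ is continuous.

**V Proof** Let $\mathfrak S\subseteq\mathcal{OO}(X)$ be Scott open. We check the three conditions for $S:=e^{-1}(\mathfrak S)$.

For (O1), note that $e(t,M)\subseteq e(t,M')\subseteq e(t)$ when $M\subseteq M'$.

For (O2), note that $e(t)$ is the union of the directed family $(e(t,M))_M$.

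Suppose (O3) fails at $(t,M)\in S$. Then there are $t_j\in\mathbb T\setminus M$ outside $S$ that converge to $t$ in the circle. Since every open subset of $X$ obeys (O3), the $t_j$ converge to $(t,M)$ in $X$. By 3 II they lie in $S$ eventually, a contradiction. ∎

**VI Definition** Put $E:=\mathcal O(X)$ and $D:=\mathcal O(E)$, and let $\mu$ be the probability valuation $e_*\mu_0$ on $D$.

### 3.2 The Second Valuation

**6 Definition** For $y\in\mathbb T$ and $N\in\mathcal N$ put

$$G_y:=\pi^{-1}(y+G),\qquad T_N:=(\mathbb T\setminus N)\ \cup\ \{(t,M)\colon N\subseteq M\}.$$

The set $G_y$ is open because $\pi$ is continuous. The set $T_N$ is open too: (O2) is witnessed by $(t,N)$, while (O1) and (O3) hold because $N\subseteq M$ entails $\mathbb T\setminus M\subseteq\mathbb T\setminus N$.

Note that $\mu_0(T_N)=1$, that $T_N$ shrinks as $N$ grows, and that $T_N$ is disjoint from $\pi^{-1}(N)$. Our random open set will be $T_N\cup G_y$, with $y$ uniformly distributed, in the limit of large $N$.

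**II Notation** For Scott open $\mathcal S\subseteq E$ and $U\in E$ write

$$\langle\mathcal S,U\rangle\ :=\ \{y\in\mathbb T\colon U\cup G_y\in\mathcal S\}.$$

This expression preserves arbitrary unions and finite intersections in $\mathcal S$. In $U$ it is monotone and preserves directed unions.

**III Lemma** The set $\langle\mathcal S,U\rangle$ is open in $\mathbb T$.

**IV Proof** Let $H_k$ be the set of points at distance more than $1/k$ from $\mathbb T\setminus G$. These open sets increase to $G$. So given $y\in\langle\mathcal S,U\rangle$ there is $k$ with $U\cup\pi^{-1}(y+H_k)\in\mathcal S$. For $y'$ within $1/k$ of $y$ we have $y+H_k\subseteq y'+G$, and thus $y'\in\langle\mathcal S,U\rangle$. ∎

**V Lemma** For each Scott open $\mathcal S\subseteq E$ the set

$$\mathcal S^\circ\ :=\ \bigcap_{N\in\mathcal N}\langle\mathcal S,T_N\rangle$$

equals $\langle\mathcal S,T_N\rangle$ for all sufficiently large $N\in\mathcal N$.

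**VI Proof** Pick a countable dense subset $\{y_k\}_k$ of $\mathbb T\setminus\mathcal S^\circ$, and $N_k\in\mathcal N$ with $y_k\notin\langle\mathcal S,T_{N_k}\rangle$. Let $N\in\mathcal N$ contain the negligible set $\bigcup_kN_k$. The complement of $\langle\mathcal S,T_N\rangle$ is closed and contains every $y_k$, so it contains $\mathbb T\setminus\mathcal S^\circ$. ∎

**VII Definition** Put $\nu(\mathcal S):=\lambda(\mathcal S^\circ)$.

By V the set $\mathcal S^\circ$ is open, and $\mathcal S\mapsto\mathcal S^\circ$ preserves finite unions and intersections. So $\nu$ has all the properties of a probability valuation on $E$, except perhaps the preservation of directed suprema.

**VIII Warning** The map $\mathcal S\mapsto\mathcal S^\circ$ does not preserve directed unions. Indeed, fix $y$, and for finite $F\subseteq\mathbb T\setminus(y+G)$ let $\mathcal S_F:=\{U\in E\colon U\cap F\neq\varnothing\}$. Then $y$ lies in no $\mathcal S_F^\circ$. It does lie in $(\bigcup_F\mathcal S_F)^\circ$, because every $T_N$ meets $\mathbb T\setminus(y+G)$.

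**7** This defect disappears in $L^\infty(\mathbb T)$. The reason is that on a thick set one negligible set serves for all $\mathcal S$ at once, in the following sense.

**II Proposition** Let $P$ be thick, and let $N:=N_P$ be as in 4 IV. For every Scott open $\mathcal S\subseteq E$,

$$P\cap\mathcal S^\circ=\varnothing\quad\Longrightarrow\quad P\cap\langle\mathcal S,T_N\rangle=\varnothing.$$

**III Proof** Assume $P\cap\mathcal S^\circ=\varnothing$, and call $U\in E$ *good* when $P\cap\langle\mathcal S,U\rangle=\varnothing$. By 6 V there is a negligible $N'\supseteq N$ for which $T_{N'}$ is good. Directed unions of good sets are good, so Zorn's lemma gives a set $U$ that is maximal among the good sets with

$$T_{N'}\ \subseteq\ U\ \subseteq\ T_N.$$

We'll show that $U=T_N$ by enlarging $U$ within one fibre of $\pi$ at a time.

**IV** *(One fibre)* Let $t\notin N$, and let $U'$ be open with $U\subseteq U'\subseteq T_N$ and $U'\setminus U\subseteq\pi^{-1}(t)$. We claim that $U'=U$.

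By maximality it suffices to show that $U'$ is good. If it is not, then $P\cap\langle\mathcal S,U'\rangle$ is a non-empty relatively open subset of $P$, by 6 III. By 4 IV it contains some $y\in t-G$. Then $\pi^{-1}(t)\subseteq G_y$, and so

$$U\cup G_y\ =\ U'\cup G_y\ \in\ \mathcal S.$$

This contradicts the goodness of $U$.

**V** *(Points)* Given $t\notin N$, consider

$$U'\ :=\ U\ \cup\ \{t\}\ \cup\ \{(t,M)\colon N'\setminus\{t\}\subseteq M\}.$$

This set lies in $T_N$, because $N\subseteq N'\setminus\{t\}$. To see that it is open we need only inspect the added elements. Condition (O1) is clear, and (O2) is witnessed by $(t,N'\setminus\{t\})$. Condition (O3) holds because for each added pair

$$\mathbb T\setminus M\ \subseteq\ \{t\}\cup(\mathbb T\setminus N')\ \subseteq\ U'.$$

So $U'=U$ by IV. Hence $\mathbb T\setminus N\subseteq U$.

**VI** *(Pairs)* Given $t\notin N$, consider now

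$$U'\ :=\ U\ \cup\ \{(t,M)\colon N\subseteq M\}\ \subseteq\ T_N.$$

For each added pair we have $t\in\mathbb T\setminus M\subseteq\mathbb T\setminus N\subseteq U$ by V, so $U'$ is open. Thus $U'=U$ by IV. It follows that $U=T_N$, and so $T_N$ is good. ∎

**VII Corollary** The map that sends $\mathcal S$ to the indicator function of $\mathcal S^\circ$ in $L^\infty(\mathbb T)$ preserves directed suprema, and $\nu$ is a probability valuation on $E$.

**VIII Proof** Let $\mathcal S$ be the union of a directed family $(\mathcal S_i)_i$ of Scott open sets. The open set $V:=\bigcup_i\mathcal S_i^\circ$ lies in $\mathcal S^\circ$, and $\lambda(V)=\sup_i\nu(\mathcal S_i)$. So for both claims it suffices to show that $\mathcal S^\circ\setminus V$ is negligible.

If it is not, it contains a thick set $P$. This $P$ misses every $\mathcal S_i^\circ$, and hence, by II, every $\langle\mathcal S_i,T_{N_P}\rangle$. So $P$ misses their union, $\langle\mathcal S,T_{N_P}\rangle$. But $P\subseteq\mathcal S^\circ\subseteq\langle\mathcal S,T_{N_P}\rangle$ and $P\neq\varnothing$, a contradiction. ∎

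### 3.3 The Two Integrals

**8** It remains to pair the two valuations, which we do by means of

$$W\ :=\ \{(\mathcal S,U)\in D\times E\colon U\in\mathcal S\}.$$

This set is Scott open, since its indicator function preserves directed suprema in each variable.

**II Theorem** For the probability valuations $\mu$ and $\nu$ on the complete lattices $D$ and $E$,

$$\int_D\nu(W_{\mathcal S})\,d\mu(\mathcal S)=\varepsilon\qquad\text{and}\qquad\int_E\mu(W^U)\,d\nu(U)=1.$$

In particular, the monad $\mathcal V$ on the category of dcpos is not commutative.

**III Proof** Let $x\in X$. When $\pi(x)\in N$ we have $x\notin T_N$, and so

$$\langle e(x),T_N\rangle\ =\ \{y\colon x\in G_y\}\ =\ \pi(x)-G.$$

Hence $\nu(e(x))=\varepsilon$. As $W_{\mathcal S}=\mathcal S$, the first integral is $\int_X\nu(e(x))\,d\mu_0(x)=\varepsilon$.

For the second, note that $e^{-1}(W^U)=U$, so that $\mu(W^U)=\mu_0(U)$. Let $r<1$. The Scott open set $\{U\in E\colon\mu_0(U)>r\}$ contains every $T_N\cup G_y$, so $\nu$ gives it the value $1$. Integrating over $r$ yields $\int_E\mu_0(U)\,d\nu(U)=1$. ∎

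## Chapter 4. The Extent of the Failure

### 4.1 Sobriety

**9** A dcpo is **sober** when each irreducible closed subset has a greatest element. Many pathologies of dcpos stem from a lack of sobriety [10]. This one does not, because every valuation can be lifted to a sober dcpo.

**II Proposition** For every non-empty dcpo $L$ there are a sober dcpo $L'$ and a Scott continuous $p\colon L'\to L$ such that each probability valuation on $L$ is $p_*\rho'$ for some probability valuation $\rho'$ on $L'$.

**III Proof** Let $K$ be a disjoint union of uncountable sets $K_d$, one for each $d\in L$, and let $Z:=\{0,1\}^K$ with its Haar probability measure $m$. Choose a map $p\colon Z\to L$ with $p(z)=d$ whenever $z$ agrees with the indicator function of $K_d$ outside a countable set.

By Kakutani's theorem on completion regularity [2, 415E], every closed subset of $Z$ of positive measure contains a non-empty set that depends on countably many coordinates only. It therefore meets every fibre $Z_d:=\{z\in Z\colon p(z)=d\}$. By inner regularity, the outer measure $m^*$ satisfies

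$$m^*(V\cap Z_d)=m(V)\qquad\text{for all open }V\subseteq Z. \tag{1}$$

**IV** *(The dcpo)* Let $z\in Z$, and let $\Delta\subseteq L$ be directed with supremum $p(z)$. Consider the directed set of pairs $(V,d)$, where $V$ is an open neighbourhood of $z$ (ordered by reverse inclusion) and $d\in\Delta$. Let $\Gamma_{z,\Delta}$ be the poset of its proper ideals, an ideal being a directed lower set. Principal ideals are proper, because $z$ is not isolated.

Let $L'$ be the disjoint union of $Z$, ordered discretely, and all the $\Gamma_{z,\Delta}$. For an ideal $I$ and $z'\in Z$ we put

$$I\le z'\quad\iff\quad z'\in V\text{ and }d\le p(z')\text{ for all }(V,d)\in I.$$

A directed subset of $L'$ either has a point of $Z$ as greatest element, or lies in one $\Gamma_{z,\Delta}$. In the latter case its union is an ideal. If this ideal is proper, it is the supremum. If not, $z$ is the only upper bound. So $L'$ is a dcpo. The same description shows that

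$$p(I):=\textstyle\bigvee\{d\colon(V,d)\in I\}$$

extends $p$ to a Scott continuous map $L'\to L$.

**V** *(Lifting)* For Scott open $S\subseteq L'$ and $d\in L$, let $V_d(S)$ be the largest open $V\subseteq Z$ such that $S$ contains every $z\in V$ with $d\le p(z)$. It grows with $d$ and with $S$.

Let $\Delta\subseteq L$ be directed with supremum $d$. If $z\in S\cap Z_d$, then $S$ contains a principal ideal from $\Gamma_{z,\Delta}$, and thus all points of $Z$ above it. This shows that

$$S\cap Z_d\ \subseteq\ \textstyle\bigcup_{c\in\Delta}V_c(S). \tag{2}$$

Taking $\Delta=\{d\}$ gives $S\cap Z_d=V_d(S)\cap Z_d$. Since $m$ preserves directed unions of open sets, it follows from (1) that

$$m_d(S)\ :=\ m^*(S\cap Z_d)\ =\ m(V_d(S))$$

defines a probability valuation on $L'$. By (1) and (2), the map $d\mapsto m_d(S)$ is Scott continuous. Further, $p_*m_d$ is the point mass at $d$. So given a probability valuation $\rho$ on $L$, the valuation $\rho'(S):=\int m_d(S)\,d\rho(d)$ satisfies $p_*\rho'=\rho$.

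**VI** *(Sobriety)* For open $V\subseteq Z$, the union of $V$ with the set of all ideals that contain some $(V',d)$ with $V'\subseteq V$ is Scott open in $L'$. Disjoint sets $V$ give disjoint Scott open sets. So an irreducible closed set $C\subseteq L'$ contains at most one point of $Z$.

If there is such a point and it lies above all of $C$, we're done. Otherwise some ideal in $C$ lies below no point of $C\cap Z$. By the definition of the order the same is then true of some principal ideal $I_0\in C$, say $I_0\in\Gamma:=\Gamma_{z,\Delta}$. As $I_0\le z$, we have $z\notin C$.

Now $C$ is the union of the closed sets $C\cap\Gamma$ and $\{c\in C\colon I_0\not\le c\}$, and the second omits $I_0$. Hence $C\subseteq\Gamma$. For each pair $(V,d)\in\bigcup C$, the set $\{I\in C\colon(V,d)\in I\}$ is non-empty and relatively open in $C$. Any two such sets meet, by irreducibility. So the principal ideals in $C$ form a directed set, and its supremum is the greatest element of $C$. ∎

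### 4.2 Several Variables

**10 Notation** Let $\rho$ be a probability valuation on a dcpo $L$, and let $f\colon L^n\to[0,\infty)$ be bounded and Scott continuous. For a permutation $\sigma$ of $\{1,\dots,n\}$ write

$$I_\sigma(f)\ :=\ \int\!\cdots\!\int f(u_1,\dots,u_n)\ d\rho(u_{\sigma(n)})\cdots d\rho(u_{\sigma(1)}),$$

so that $u_{\sigma(1)}$ is sampled first.

**II Theorem** A family $(c_\sigma)_\sigma$ in $[0,\infty)$ is of the form $(I_\sigma(f))_\sigma$, for some $L$, $\rho$ and $f$, if and only if the $c_\sigma$ are all zero or all non-zero. In that case $L$ may be taken to be a complete lattice, or alternatively a sober dcpo.

**III Proof** There is a largest open set on which $\rho$ vanishes. Call its complement $C$. A Scott continuous function $L\to[0,\infty)$ has integral zero iff it vanishes on $C$. By induction, $I_\sigma(f)=0$ iff $f$ vanishes on $C^n$, and this condition does not involve $\sigma$.

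**IV** Conversely, the zero family is given by $f=0$, so suppose every $c_\sigma>0$. With $D$, $E$, $\mu$, $\nu$, $W$ as in 8 II, put $L:=(D\times E)^n$. Let $\rho$ be the valuation obtained by integrating out the $2n$ coordinates against $\mu$ and $\nu$ in some fixed order, see 2 III.

Write the variable $u_i\in L$ as $((x_{ij},y_{ij}))_j$, and define for each permutation $\tau$

$$f_\tau(u_1,\dots,u_n)\ :=\ \prod_{k=1}^{n-1}\mathbf 1_W\bigl(x_{\tau(k+1),\tau(k)},\ y_{\tau(k),\tau(k+1)}\bigr).$$

Different factors involve disjoint sets of coordinates, so $I_\sigma(f_\tau)$ is the product of their iterated integrals. By 8 II the $k$-th factor contributes $1$ when $u_{\tau(k)}$ is sampled before $u_{\tau(k+1)}$, and $\varepsilon$ otherwise. Thus $I_\sigma(f_\tau)$ equals $1$ when $\sigma=\tau$, and is at most $\varepsilon$ when $\sigma\neq\tau$.

The matrix $(I_\sigma(f_\tau))_{\sigma,\tau}$ therefore tends to the identity as $\varepsilon\to0$. For small $\varepsilon$ the system $\sum_\tau I_\sigma(f_\tau)\,a_\tau=c_\sigma$ has a solution close to $(c_\tau)_\tau$, and so one with every $a_\tau>0$. Take $f:=\sum_\tau a_\tau f_\tau$.

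For the sober version, replace $\rho$ by its lift $\rho'$ from 9 II, and $f$ by $f\circ(p\times\dots\times p)$. By 2 III this changes no iterated integral. ∎

### 4.3 Ceilings and Rectangles

**11** For a positive result we attach a commutative von Neumann algebra to an arbitrary valuation $\mu$ on an arbitrary space $X$.

By the Smiley–Horn–Tarski theorem [7], $\mu$ extends to a finitely additive positive measure on the Boolean algebra of sets generated by $\mathcal O(X)$. On the clopen subsets of the Stone space of this algebra it is countably additive, by compactness. We thus get a finite complete measure space $\Omega_\mu$, and a lattice homomorphism $U\mapsto[U]$ from $\mathcal O(X)$ to the projections of $L^\infty(\Omega_\mu)$, with

$$\omega_\mu([U])=\mu(U).$$

Here $\omega_\mu$ is the integral, which is faithful and normal [15, 51 IX]. Since $\mu$ preserves directed suprema, so does $U\mapsto[U]$.

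**II Definition** The **ceiling** of an arbitrary subset $A\subseteq X$ is the projection

$$\lceil A\rceil\ :=\ \textstyle\bigwedge\{[U]\colon A\subseteq U\in\mathcal O(X)\}.$$

It is monotone in $A$, and $\lceil U\rceil=[U]$ for open $U$.

**III Lemma** We have $\lceil\bigcup_nA_n\rceil=\bigvee_n\lceil A_n\rceil$ for all $A_1,A_2,\ldots\subseteq X$.

**IV Proof** Let $\delta>0$. By normality there are open $U_n\supseteq A_n$ with $\omega_\mu([U_n]-\lceil A_n\rceil)\le2^{-n}\delta$. Then

$$\textstyle\bigvee_n\lceil A_n\rceil\ \le\ \lceil\bigcup_nA_n\rceil\ \le\ \bigvee_n[U_n],$$

and the values of $\omega_\mu$ on the outer terms differ by at most $\delta$. As $\delta$ was arbitrary and $\omega_\mu$ is faithful, the first inequality is an equality. ∎

**12 Definition** Given spaces $X$ and $Y$, call $W\subseteq X\times Y$ **admissible** when its sections are open, and the maps $x\mapsto W_x$ and $y\mapsto W^y$ are continuous into the dcpos $\mathcal O(Y)$ and $\mathcal O(X)$.

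Both sides of (F) make sense for such $W$. Every Scott open subset of a product of two dcpos is admissible.

**II Theorem** Let $\mu$ and $\nu$ be valuations on spaces $X$ and $Y$. Let $W=\bigcup_nA_n\times B_n$ be admissible, where $A_1,A_2,\ldots\subseteq X$ and $B_1,B_2,\ldots\subseteq Y$ are arbitrary. Then both sides of (F) equal

$$s\ :=\ (\omega_\mu\otimes\omega_\nu)\bigl(\textstyle\bigvee_n\lceil A_n\rceil\otimes\lceil B_n\rceil\bigr),$$

where $\omega_\mu\otimes\omega_\nu$ is the integral on $\Omega_\mu\times\Omega_\nu$.

**III Proof** By symmetry it suffices to show that $\int h\,d\mu=s$ for $h(x):=\nu(W_x)$.

**IV** *(At least $s$)* Fix $N$, and let $q_1,\dots,q_k$ be the atoms of the Boolean algebra generated by $\lceil B_1\rceil,\dots,\lceil B_N\rceil$. The functions $h_j(x):=\omega_\nu([W_x]\,q_j)$ add up to $h$. They are lower semicontinuous, because $W$ is admissible and $V\mapsto\omega_\nu([V]\,q_j)$ is Scott continuous.

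Let $C_j$ be the union of the $A_n$ with $n\le N$ and $q_j\le\lceil B_n\rceil$. For $x\in A_n$ we have $\lceil B_n\rceil\le[W_x]$, so $h_j$ takes the value $\omega_\nu(q_j)$ on $C_j$. For $r<\omega_\nu(q_j)$ the open set $\{h_j>r\}$ thus contains $C_j$, whence

$$\int h\,d\mu\ \ge\ \sum_j\omega_\mu(\lceil C_j\rceil)\,\omega_\nu(q_j)\ =\ (\omega_\mu\otimes\omega_\nu)\bigl(\textstyle\bigvee_{n\le N}\lceil A_n\rceil\otimes\lceil B_n\rceil\bigr),$$

using 11 III for the equality. Now let $N\to\infty$.

**V** *(At most $s$)* Pick measurable sets $\hat A_n\subseteq\Omega_\mu$ and $\hat B_n\subseteq\Omega_\nu$ that represent the ceilings. Let $g(\xi)$ be the measure of the section of $\bigcup_n\hat A_n\times\hat B_n$ at $\xi\in\Omega_\mu$. Then $\omega_\mu(g)=s$ by the classical Fubini theorem.

Given $r\ge0$, let $F$ range over the finite sets of indices with $\omega_\nu(\bigvee_{n\in F}\lceil B_n\rceil)>r$. Since $[W_x]=\bigvee\{\lceil B_n\rceil\colon x\in A_n\}$ by 11 III, we have

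$$\{h>r\}=\bigcup_F\bigcap_{n\in F}A_n\qquad\text{and}\qquad\{g>r\}=\bigcup_F\bigcap_{n\in F}\hat A_n.$$

There are countably many $F$, so the ceiling of the first set is below $\bigvee_F\bigwedge_{n\in F}\lceil A_n\rceil$, again by 11 III. Hence $\mu\{h>r\}$ is at most the measure of $\{g>r\}$. Integrating over $r$ gives $\int h\,d\mu\le s$. ∎

### 4.4 The Centre

**13 Definition** A valuation $\mu$ on a dcpo $D$ is **central** [9] when (F) holds for all $E$, $\nu$ and $W$. It is **point-continuous** [6] when for every open $U$ and $r<\mu(U)$ there is a finite $F\subseteq U$ such that $\mu(V)>r$ for all open $V\supseteq F$.

Every point-continuous valuation on a dcpo is central [8, 9].

**II Proposition** Let $\beta$ be a valuation on a second countable space $B$, and let $p\colon B\to D$ be a continuous map into a dcpo. Then $p_*\beta$ is central.

**III Proof** Given a Scott open $W\subseteq D\times E$, the set $R:=\{(b,y)\colon(p(b),y)\in W\}$ is admissible, and has the same iterated integrals as $W$. Letting $J$ range over a countable base of $B$, we have

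$$R\ =\ \textstyle\bigcup_J\ J\times\{y\colon J\subseteq R^y\}.$$

Now apply 12 II. ∎

**IV Theorem** On dcpos, and already on complete lattices, both inclusions

$$\{\text{point-continuous valuations}\}\ \subseteq\ \{\text{central valuations}\}\ \subseteq\ \{\text{all valuations}\}$$

can be strict.

**V Proof** The second can be strict by 8 II. For the first we vary the example of [3], using a Bernstein set $B\subseteq\mathbb T$: both $B$ and its complement meet every uncountable closed set.

Since $B$ has outer measure $1$, the formula $\beta(V\cap B):=\lambda(V)$ defines a probability valuation on $B$. The map $e\colon B\to\mathcal{OO}(B)$ is continuous by 3 II, as $B$ is metrisable. So $e_*\beta$ is central by II.

The Scott open set $\mathfrak S:=\{\mathcal S\in\mathcal{OO}(B)\colon B\in\mathcal S\}$ has $(e_*\beta)(\mathfrak S)=1$. To see that $e_*\beta$ is not point-continuous, it suffices to give each $\mathcal S\in\mathfrak S$ open neighbourhoods of arbitrarily small measure.

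Call an open arc $J$ *removable* when $B\setminus\overline J\in\mathcal S$. If $z\notin B$, then $B$ is the increasing union of the sets $B\setminus\overline J$ as $J$ shrinks to $z$, so $z$ lies in a removable arc. The points in no removable arc therefore form a closed subset of $\mathbb T$ contained in $B$, which must be countable. Given $\delta>0$, we can thus find removable arcs $J_1,\dots,J_k$ whose union has measure above $1-\delta$. Then

$$\{\mathcal T\in\mathcal{OO}(B)\colon B\setminus\overline{J_i}\in\mathcal T\text{ for all }i\}$$

is a Scott open neighbourhood of $\mathcal S$ of measure $\beta(B\setminus\bigcup_i\overline{J_i})<\delta$. ∎

**VI Problem** Is there a description of the central valuations on a dcpo that does not quantify over all other dcpos?

**14 Conclusion** The submonads of [4, 8, 9] were introduced because commutativity of $\mathcal V$ could not be proven. By 8 II some restriction is necessary, and by 10 II it is not enough to restrict to complete lattices, or to sober dcpos. On the other hand, by 13 IV a commutative submonad can contain more than the point-continuous valuations.
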